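\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
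\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\PR}{\mathcal{P}_{\mathbb{R}}}
\newcommand{\fI}{\mathrm{I}}
\newcommand{\fII}{\mathrm{II}}
\title{The Closure of the Constant Mean Curvature Tori in Euclidean Three-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the closure of the constant mean curvature tori in Euclidean three-space, both among spectral curves and among nonspherical simply connected surfaces.
For every $g\geq2$, the nonsingular spectral curves of genus $g$ whose differentials vanish at the Sym point form a real-analytic manifold of dimension $2g-2$, and the spectral curves of tori are a countable dense subset of it.
The density was conjectured by Carberry and Schmidt and was known only for $g=2$.
We deduce that every constant mean curvature plane of spectral genus $g$ is a limit of tori of spectral genus $g+2$.
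Finally, we remove the hypothesis of finite type.
Every constant mean curvature immersion of a simply connected plane domain with constant nonzero Hopf differential is a smooth limit of tori, and every nonspherical simply connected limit of tori factors through such an immersion.
In particular, any constant mean curvature surface can be approximated by closed tori near each of its nonumbilic points.
\end{abstract}

\section{Introduction}

The first immersed tori of constant mean curvature (CMC) in $\bbR^3$ were found by Wente~\cite{Wen86}.
Soon afterwards Pinkall and Sterling~\cite{PS89}, Hitchin~\cite{Hit90} and Bobenko~\cite{Bob91} described all such tori by means of a real hyperelliptic curve, the spectral curve.
This curve carries a distinguished plane of meromorphic differentials.
The surface closes up to a torus when these differentials have a common root on the unit circle, the Sym point, and certain of their integrals are rationally related.
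Both conditions are transcendental, so the description leaves open how plentiful the tori are.

Tori exist in each spectral genus $g\geq2$, by work of Ercolani, Kn\"orrer and Trubowitz~\cite{EKT93} and of Jaggy~\cite{Jag94} near degenerate curves.
Carberry and Schmidt proved that the spectral curves of CMC tori in $\bbS^3$ are dense among all spectral curves~\cite{CS16a}.
For $\bbR^3$ they conjectured that the closure is the whole set $\calS^g$ of curves with a common root on the unit circle~\cite{CS16a,CS16b}.
They showed that the closure contains the points at which the variety of curves with a common root has maximal dimension.
This settles $g=2$, where Carberry, Kilian, Klein and Schmidt went on to parametrize the closure by a triangle~\cite{CKKS21}.
In higher genus the differentials may have several common roots, or a multiple one, and the deformation theory of the pair of differentials degenerates.
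Such curves are also excluded from the recent theory of isoperiodic sets of Hasse, Ogilvie and Schmidt~\cite{HOS26}, which is our starting point.
That paper records that the closure is known only for $g=2$, and that the spectral curves of tori are believed to form a totally disconnected set.

In this paper we first settle both questions, in every genus and without any nondegeneracy assumption.
We show that the curves with a common root at $\lambda=1$ form a real-analytic manifold of dimension $2g-2$, in which the spectral curves of tori are countable and dense (Theorem~\ref{thm:closure}).
The main idea is to exchange the roles of the poles and the Sym point.
By reciprocity, the two differentials vanish at the Sym point exactly when a \emph{single} differential with poles at the Sym point vanishes at $\lambda=0$.
Deformations of this one differential are not affected by further common roots of the pair.

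We then ask the same question about the surfaces themselves: which CMC surfaces are limits of CMC tori?
Two small handles suffice to create a Sym point on any spectral curve (Theorem~\ref{thm:two handles}), and so every CMC plane of spectral genus $g$ is a limit of tori of spectral genus $g+2$ (Theorem~\ref{thm:finite type}).
Although every torus is of finite type, this imposes no restriction on the limits.
Every conformal CMC immersion of a simply connected plane domain with constant nonzero Hopf differential is a smooth limit of tori (Theorem~\ref{thm:approximation}).
Conversely, every nonspherical simply connected limit of tori factors through such an immersion (Theorem~\ref{thm:limits}).
For the sinh-Gordon equation this is the analogue of Runge's theorem on polynomial approximation, with doubly periodic solutions in place of polynomials (Corollary~\ref{cor:sinh}).

Several tools are borrowed.
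The Whitham equations and the period map to a Grassmannian are used as in~\cite{CS16a,CS16b,HOS26}.
For the general theory of differentials normalized by the reality of their periods, see Grushevsky and Krichever~\cite{GK11}.
The effect of one small handle on the winding number was found in~\cite[Section~3]{CS16b}, and the opening of nodes is studied systematically in~\cite{Ogi26}.
Our approximation by surfaces of finite type applies optimal truncation, a device from averaging theory~\cite{Nei84}, to a holomorphic version of the recursion of Pinkall and Sterling.

\subsection{Spectral Curves and the Sets \texorpdfstring{$\calS^g_1$ and $\calT^g_1$}{S and T}}

Let $\PR^m$ be the real vector space of polynomials $p$ of degree at most $m$ with $\lambda^m\overline{p(\bar\lambda^{-1})}=p(\lambda)$.
We have $\PR^m\PR^n\subset\PR^{m+n}$, and
\begin{equation}
\label{eq:reality}
\lambda+1,\ i(\lambda-1)\in\PR^1,
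\qquad
i\bigl(\lambda p'-\tfrac m2p\bigr)\in\PR^m\quad\text{for }p\in\PR^m.
\end{equation}
Let $\calA^g$ be the set of $a\in\PR^{2g}$ with simple roots, with $|a(0)|=1$, and with $\lambda^{-g}a(\lambda)>0$ on $\bbS^1$.
It is a real-analytic manifold of dimension $2g$, with the $g$ roots in the open unit disc $\bbD$ as local coordinates.
The circle acts on it by the rotations $a(\lambda)\mapsto e^{ig\phi}a(e^{-i\phi}\lambda)$.
The space $\calH^g_0$ of~\cite{HOS26} is the slice $a(0)=1$.
We use the rotations instead to place the Sym point at $\lambda=1$.

For $a\in\calA^g$ let $\Sigma_a$ be the compact curve $\nu^2=\lambda a(\lambda)$, with the involutions
\[
\sigma(\lambda,\nu)=(\lambda,-\nu),
\qquad
\rho(\lambda,\nu)=(\bar\lambda^{-1},\bar\lambda^{-g-1}\bar\nu).
\]
The word \emph{odd} always refers to $\sigma$.
We write $P_0,P_\infty$ for the points over $\lambda=0,\infty$, and $y_\pm$ for the two points over $\lambda=1$.
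Put
\[
\Theta_b=\frac{b(\lambda)\,\dd\lambda}{\lambda\nu},
\qquad
\calB_a=\{b\in\PR^{g+1}\mid\Theta_b\text{ has purely imaginary periods}\}.
\]
The reality of $b$ is equivalent to $\rho^*\Theta_b=-\overline{\Theta_b}$.
We use three standard facts, which are proved in~\cite[Section~1.2]{HOS26}.
\begin{enumerate}
\item[(F1)] There is a canonical basis of homology $A_1,\dots,A_g,B_1,\dots,B_g$ with $\rho_*A_j=-A_j$.
\item[(F2)] The map $\calB_a\to\bbC$, $b\mapsto b(0)$, is an isomorphism of real vector spaces.
\item[(F3)] For $g\geq2$, an element $b\in\calB_a$ is determined by the $B$-periods of $\Theta_b$.
\end{enumerate}
A residue-free differential with $\rho^*\omega=-\bar\omega$ has a real period along any cycle $A$ with $\rho_*A=-A$.
If its periods are imaginary, then this period vanishes.

For $b\in\calB_a$ the form $\Real\Theta_b$ has a unique odd primitive $h_b$, which is harmonic away from $P_0$ and $P_\infty$.
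The function $h_b\circ\rho+h_b$ is constant and odd, so $h_b$ vanishes over $\bbS^1$.
In particular the integral of $\Theta_b$ along a path from $y_-$ to $y_+$, which we call a \emph{Sym integral}, is imaginary.

\begin{definition}
Let $\calS^g_1$ be the set of $a\in\calA^g$ such that $b(1)=0$ for all $b\in\calB_a$.
Let $\calT^g_1$ be the set of $a\in\calS^g_1$ for which $\calB_a$ has a basis whose periods and Sym integrals lie in $2\pi i\bbZ$.
Let $\calS^g$ and $\calT^g$ be the sets of elements of $\calH^g_0$ that can be rotated into $\calS^g_1$ and $\calT^g_1$, respectively.
\end{definition}

Thus $\calT^g$ is the set of nonsingular spectral curves of CMC tori in $\bbR^3$, as described by conditions (P1)--(P5) of~\cite{HOS26}.

\subsection{Limits of Tori}

Unless stated otherwise, CMC surfaces are oriented and have mean curvature $H=1$.
The Hopf differential is the holomorphic quadratic differential $\calQ$ with $\fII-\fI=\Real\calQ$.
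An immersion of a domain in the plane $z=x+iy$ is \emph{in normal form} if
\[
\fI=e^{2u}(\dd x^2+\dd y^2),
\qquad
\fII=\fI+\dd x^2-\dd y^2,
\]
that is, if it is conformal and CMC with $\calQ=\dd z^2$.
Its Gauss equation is the sinh-Gordon equation
\begin{equation}
\label{eq:sinh}
\Delta u+2\sinh2u=0,
\end{equation}
and on a simply connected domain every real solution comes from such an immersion.
Any CMC surface can be put in normal form near a nonumbilic point.
Any CMC torus is covered by a doubly periodic immersion of $\bbC$ in normal form.

\begin{definition}
A CMC immersion $f:M\to\bbR^3$ is a \emph{limit of tori} if there are CMC tori $f_n:T_n\to\bbR^3$, an increasing exhaustion of $M$ by open sets $M_n$, and smooth maps $\phi_n:M_n\to T_n$, such that $f_n\circ\phi_n\to f$ in $C^\infty_{\mathrm{loc}}(M)$.
\end{definition}

\section{The Closure of the Spectral Curves of Tori}
\label{sec:closure}

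The proof of the conjecture has two halves.
First we show that $\calS^g_1$ is a manifold of the expected dimension.
Then we show that a period map from $\calS^g_1$ to a Grassmannian of the same dimension has discrete fibers.
We begin by replacing the plane $\calB_a$ with one differential.
For $p\in\PR^{g+1}$ put
\[
\Omega_p=\frac{p(\lambda)\,\dd\lambda}{(\lambda-1)^2\,\nu}=\frac{\lambda}{(\lambda-1)^2}\,\Theta_p.
\]
These are exactly the odd differentials with $\rho^*\Omega=-\bar\Omega$ that have at most double poles at $y_\pm$ and no other poles.

\begin{lemma}
\label{lem:reciprocity}
For $a\in\calA^g$, the $p\in\PR^{g+1}$ for which $\Omega_p$ is residue-free with imaginary periods form a line.
It is spanned by a polynomial $p_a$ with $p_a(1)=1$, which depends real-analytically on $a$.
For all $b\in\calB_a$,
\begin{equation}
\label{eq:reciprocity}
\frac{b(1)}{a(1)}=4\Real\frac{b(0)\,p_a(0)}{a(0)}.
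\end{equation}
Consequently $\calS^g_1=\{a\in\calA^g\mid p_a(0)=0\}$.
\end{lemma}
\begin{proof}
On a compact Riemann surface there is a unique differential with prescribed residue-free principal parts and imaginary periods.
Prescribe the principal parts $\nu(y_\pm)^{-1}(\lambda-1)^{-2}\dd\lambda$ at $y_\pm$.
By uniqueness the resulting differential $\Omega$ is odd and satisfies $\rho^*\Omega=-\bar\Omega$, so $\Omega=\Omega_{p_a}$ with $p_a(1)=1$.
Uniqueness also shows that any $p$ as in the statement equals $p(1)p_a$.
As the unique solution of a real linear system with real-analytic coefficients, $p_a$ is real-analytic in $a$.

Cut $\Sigma_a$ along the basis in (F1) and let $q$ be a primitive of $\Theta_b$ on the resulting polygon.
Both $\Theta_b$ and $\Omega$ have vanishing $A$-periods, so by Riemann's reciprocity law the residues of $q\,\Omega$ sum to zero.
Each of $y_\pm$ contributes $b(1)/a(1)$.
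At $P_0$ the function $\nu$ is a local coordinate, and
\[
q=-\frac{2b(0)}{\nu}+O(1),
\qquad
\Omega=\Bigl(\frac{2p_a(0)}{a(0)}+O(\nu^2)\Bigr)\dd\nu .
\]
The residue there is $-4b(0)p_a(0)/a(0)$.
By the symmetry under $\rho$, the residue at $P_\infty$ is its complex conjugate.
This gives~\eqref{eq:reciprocity}, and the last claim follows from (F2).
\end{proof}

\begin{lemma}
\label{lem:submersion}
The map $\calA^g\to\bbC$, $a\mapsto p_a(0)$, is a submersion at every point of $\calS^g_1$.
\end{lemma}
\begin{proof}
Let $a\in\calS^g_1$ and $p=p_a$.
Since $p(0)=0$, the reality condition shows that $p/\lambda$ is a nonzero polynomial of degree at most $g-1$.
The common roots of $p$ and $a$ therefore form $l$ pairs $\alpha,\bar\alpha^{-1}$ with $2l\leq g-1$.
Let $G\in\PR^{2l}$ be the product of the corresponding factors $(\lambda-\alpha)(1-\bar\alpha\lambda)$.
For $w\in\bbC$ put
\[
c=G\cdot(w+\bar w\lambda^{g-2l})\in\PR^g.
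\]
Then $c(0)=G(0)w$ is an arbitrary complex number.

Because $c$ vanishes at the common roots, for each root $\alpha\in\bbD$ of $a$ we can choose a velocity $\dot\alpha$ with
\[
p(\alpha)\dot\alpha+\alpha(\alpha-1)c(\alpha)=0.
\]
These velocities define a tangent vector $\dot a\in\PR^{2g}$ to $\calA^g$, with $\dot a(\alpha)=-a'(\alpha)\dot\alpha$.
The polynomial $p\dot a-(\lambda-1)c\,(\lambda a'-ga)$ lies in $\PR^{3g+1}$ by~\eqref{eq:reality}.
It vanishes at the roots of $a$ in $\bbD$, hence also at their reflections, and so it is divisible by $a$.
Using~\eqref{eq:reality} again, we see that
\[
s=(\lambda-1)\bigl(\lambda c'-\tfrac g2c\bigr)-\frac{\lambda+1}{2}\,c+\frac{p\dot a-(\lambda-1)c\,(\lambda a'-ga)}{2a}
\]
belongs to $\PR^{g+1}$.
It has $s(0)=-c(0)/2$, and differentiation shows that
\[
\dd\Bigl(\frac{\lambda c}{(\lambda-1)\nu}\Bigr)=\Bigl(s-\frac{p\dot a}{2a}\Bigr)\frac{\dd\lambda}{(\lambda-1)^2\nu}.
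\]
Now let $\dot p$ be the derivative of $p_a$ in the direction $\dot a$.
The derivative of $\Omega_{p_a}$ at fixed $\lambda$ is given by the same right-hand side with $\dot p$ in place of $s$.
It has imaginary periods and no residues at $y_\pm$, because this holds for every $\Omega_{p_a}$.
Subtracting the exact differential, we find that $\Omega_{\dot p-s}$ has these properties too.
By Lemma~\ref{lem:reciprocity}, $\dot p-s$ is a real multiple of $p$.
Hence $\dot p(0)=s(0)=-c(0)/2$, which is arbitrary.
\end{proof}

For the second half we need to recover the curve from its two differentials.

\begin{lemma}
\label{lem:birational}
Let $(b_1,b_2)$ be a basis of $\calB_a$.
Then $\varphi_1=\Theta_{b_2}/\Theta_{b_1}$ and $\varphi_2=\dd\varphi_1/\Theta_{b_1}$ generate the field of meromorphic functions on $\Sigma_a$.
\end{lemma}
\begin{proof}
By (F2) the number $\tau=b_2(0)/b_1(0)$ is not real.
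We have $\varphi_1(P_0)=\tau$ and $\varphi_1(P_\infty)=\bar\tau$, so $\varphi_1$ is not constant.
The subfield $\bbC(\varphi_1,\varphi_2)$ corresponds to a branched covering $\pi:\Sigma_a\to\Sigma'$, and $\Theta_{b_1}=\dd\varphi_1/\varphi_2$ is the pullback of a differential on $\Sigma'$.
That differential has a pole of some order $m\geq1$ at $\pi(P_0)$.
Every point of the fiber through $P_0$ is therefore a pole of $\Theta_{b_1}$.
Since $\varphi_1$ separates $P_0$ from $P_\infty$, the fiber is $\{P_0\}$.
Comparing pole orders gives $2=(m-1)\deg\pi+1$, so $\deg\pi=1$.
\end{proof}

Let $g\geq2$.
Near any point of $\calS^g_1$ we may transport a basis as in (F1) and a path from $y_-$ to $y_+$.
By (F3) this gives a real-analytic map
\[
a\mapsto\Pi(a)=\Bigl\{\frac1{2\pi i}\Bigl(\int_{B_1}\Theta_b,\dots,\int_{B_g}\Theta_b,\int_{y_-}^{y_+}\Theta_b\Bigr)\Bigm| b\in\calB_a\Bigr\}\in\Gr(2,\bbR^{g+1})
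\]
on an open subset of $\calS^g_1$.
We have $a\in\calT^g_1$ if and only if the plane $\Pi(a)$ is rational.

\begin{lemma}
\label{lem:discrete}
The fibers of $\Pi$ are discrete.
\end{lemma}
\begin{proof}
The fibers are real-analytic sets.
By the curve selection lemma~\cite{Loj65}, a nonisolated point of such a set lies on a nonconstant real-analytic arc in the set.
So let $a_t$ be a real-analytic arc in a fiber; we show that it is constant.
Choose the basis $(b_1,b_2)$ of $\calB_{a_t}$ so that its periods and Sym integrals do not depend on $t$.
A dot denotes the $t$-derivative at fixed $\lambda$.

The differential $\dot\Theta_{b_k}$ is odd, and its only poles are at branch points and have order at most two.
It has no residues and no periods.
Hence $\dot\Theta_{b_k}=\dd(c_k/\nu)$ for a polynomial $c_k$ of degree at most $g+1$.
This is the Whitham equation
\begin{equation}
\label{eq:whitham}
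2a\dot b_k-\dot ab_k=2\lambda ac_k'-(\lambda a'+a)c_k.
\end{equation}
At each root of $a$ it makes $(c_1,c_2)$ a multiple of $(b_1,b_2)$.
Therefore $b_2c_1-b_1c_2=aQ$ with $\deg Q\leq2$.
Constancy of the Sym integrals gives $c_k(1)=0$.
Since $b_k(1)=\dot b_k(1)=0$, equation~\eqref{eq:whitham} then gives $c_k'(1)=0$.
So $Q$ vanishes to third order at $\lambda=1$, and $Q=0$ for every $t$.

Let $q_k$ be the odd primitive of $\Theta_{b_k}$ near $P_0$, so that $\dot q_k=c_k/\nu$.
As $1/q_1$ is a local coordinate, we may write $q_2=\Psi_t(q_1)$ with a meromorphic germ $\Psi_t$ at $\infty$.
Then $\Psi_t'(q_1)=b_2/b_1$, and
\[
\dot\Psi_t(q_1)=\dot q_2-\frac{b_2}{b_1}\dot q_1=-\frac{aQ}{b_1\nu}=0.
\]
Thus $\Psi_t=\Psi$ is independent of $t$.
The image of $(\varphi_1,\varphi_2)$ is an irreducible plane algebraic curve containing the nonconstant germ $(\Psi',\Psi'')$, so it too is independent of $t$.
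By Lemma~\ref{lem:birational}, each $\Sigma_{a_t}$ is its normalization.

We obtain isomorphisms $\chi_t:\Sigma_{a_t}\to\Sigma_{a_0}$ that preserve $\varphi_1$ and $\varphi_2$, and hence both differentials.
They preserve the poles $P_0$ and $P_\infty$ individually, because $\varphi_1(P_0)=\Psi'(\infty)$ is constant and not real.
The divisor of $\lambda$ is $2P_0-2P_\infty$, so $\lambda\circ\chi_t=\kappa_t\lambda$ with $\kappa_t\in\bbC^\times$.
Both differentials vanish at $\chi_t(y_+)$, so $\kappa_t$ is one of the finitely many common roots of $\calB_{a_0}$.
The roots of $a_t$ are those of $a_0$ divided by $\kappa_t$.
Hence $a_t$ takes finitely many values, and is constant.
\end{proof}

\begin{theorem}
\label{thm:closure}
Let $g\geq2$.
Then $\calS^g_1$ is a closed real-analytic submanifold of $\calA^g$ of dimension $2g-2$, and $\calT^g_1$ is a countable dense subset of it.
The set $\calT^g$ is countable, hence totally disconnected, and its closure in $\calH^g_0$ is $\calS^g$.
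\end{theorem}
\begin{proof}
The first claim follows from Lemmas~\ref{lem:reciprocity} and~\ref{lem:submersion}.
The Grassmannian $\Gr(2,\bbR^{g+1})$ also has dimension $2g-2$.
If $\dd\Pi$ were singular on a nonempty open set, then it would have constant rank less than $2g-2$ on a smaller one.
The fibers there would have positive dimension, contrary to Lemma~\ref{lem:discrete}.
So $\Pi$ is a local diffeomorphism on a dense open set.
Rational planes are dense, and therefore $\calT^g_1$ is dense.
It is countable because there are countably many rational planes, the fibers are discrete, and countably many domains of the maps $\Pi$ cover $\calS^g_1$.

Each element of $\calA^g$ has finitely many rotations in $\calH^g_0$, so $\calT^g$ is countable.
The set $\calS^g$ is closed, since $\bbS^1$ is compact.
Given $a\in\calS^g$, rotate it by an angle $\phi$ into $\calS^g_1$ and approximate it there by $a_n\in\calT^g_1$.
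A rotation by $\psi$ multiplies the constant coefficient by $e^{ig\psi}$.
So there are angles $\psi_n\to-\phi$ that rotate $a_n$ into $\calH^g_0$, and the resulting elements of $\calT^g$ converge to $a$.
\end{proof}

\section{Two Handles at the Sym Point}

In a fixed genus the tori are confined to a set of codimension two in $\calA^g$.
We now show that this restriction disappears if the genus may increase by two.
For $a\in\calA^g$ and $\alpha\in\bbD\setminus\{0\}$ with $a(\alpha)\neq0$, put
\[
a[\alpha]=|\alpha|^{-1}(\lambda-\alpha)(1-\bar\alpha\lambda)\,a\in\calA^{g+1}.
\]
Let $(b_1,b_2)$ be the basis of $\calB_a$ with $b_1(0)=1$ and $b_2(0)=i$, and put $\hat b_a=\frac12(b_1+ib_2)$.
This is the unique element of $\calB_a\otimes\bbC$ that is monic of degree $g+1$ and vanishes at $0$.
Since $\lambda^{-(g+1)/2}b_k$ is real on $\bbS^1$, the roots of $\hat b_a$ on $\bbS^1$ are exactly the common roots of $\calB_a$ on $\bbS^1$.
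We will force a root of $\hat b_a$ to cross the circle.

The first lemma is known; see~\cite[Lemma~3.4]{KPS25} and~\cite[Lemma~2.1]{Ogi26}.
We include the short proof.

\begin{lemma}
\label{lem:continuity}
Let $a\in\calA^g$, and let $r\in\PR^k$ have $k$ roots on $\bbS^1$, counted with multiplicity.
If $a_n\in\calA^{g+k}$ converges to $r^2a$, then $\hat b_{a_n}$ converges to the monic scalar multiple of $r\hat b_a$.
\end{lemma}
\begin{proof}
It suffices to show that $\calB_{a_n}\to r\calB_a$ in the Grassmannian, and for this that any subsequential limit $b$ of elements $b_n\in\calB_{a_n}$ lies in $r\calB_a$.
Away from the roots of $ra$, the differentials $\Theta_{b_n}$ converge to $\Theta=b\,\dd\lambda/(\lambda r\nu)$ on $\Sigma_a$.
So $\Theta$ has imaginary periods, and the $h_{b_n}$ converge to a primitive $h$ of $\Real\Theta$.
Over a small disc around a root of $r$, the maximum principle bounds $|h_{b_n}|$ by its boundary values.
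Hence $h$ is bounded there, its singularities are removable, and $\Theta$ has no pole over this root.
Thus $r$ divides $b$ and $b/r\in\calB_a$.
\end{proof}

In the coordinate $x$ with $\lambda=e^{ix}$ write $\Theta_{\hat b_a}=W_a(x)\,\dd x$.
For real $x$ with $\hat b_a(e^{ix})\neq0$ define
\[
k_a(x)=\Imag\frac{W_a'(x)}{W_a(x)}.
\]
This function does not vanish identically on any interval.
Otherwise $\arg W_a$ would be constant there, and $b_1,b_2$ would be linearly dependent over $\bbR$.
The next lemma is a local form of the winding number computation in~\cite[Theorem~3.5]{CS16b}.

\begin{lemma}
\label{lem:one handle}
Let $x_0\in\bbR$ satisfy $\hat b_a(e^{ix_0})\neq0$ and $k_a(x_0)\neq0$, and put $a_t=a[e^{ix_0-t}]$.
As $t\downarrow0$, one root of $\hat b_{a_t}$ tends to $e^{ix_0}$ and the others tend to the roots of $\hat b_a$.
\begin{enumerate}
\item[(i)] For small $t$, the first root lies in $\bbD$ if $k_a(x_0)<0$, and outside $\overline\bbD$ if $k_a(x_0)>0$.
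\item[(ii)] Given an open interval around $x_0$, the function $k_{a_t}$ takes both signs on it for small $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The convergence of the roots is Lemma~\ref{lem:continuity}.
After a rotation we may take $x_0=0$.
Write the first root as $e^{ix_t}$ with $x_t\to0$.
Since $a_t=\lambda(2\cosh t-2\cos x)\,a$, we have
\[
W_{a_t}(x)=\frac{(x-x_t)\,w_t(x)}{\sqrt{x^2+t^2}},
\]
where $w_t$ is holomorphic on a fixed disc around $0$ and converges uniformly there to a nonzero constant multiple of $W_a$.
The cycle around the segment $[-it,it]$ is reversed by $\rho$, so the period of $\Theta_{\hat b_{a_t}}$ along it vanishes:
\[
0=\frac1\pi\int_0^\pi(it\cos\theta-x_t)\,w_t(it\cos\theta)\,\dd\theta
=-\frac{t^2}{2}w_t'(0)+O(t^3)-x_t\bigl(w_t(0)+O(t)\bigr).
\]
Therefore $\Imag x_t=-\frac12t^2\bigl(k_a(0)+o(1)\bigr)$, which proves~(i).
For real $x$ near $0$,
\[
k_{a_t}(x)=\Imag\frac1{x-x_t}+\Imag\frac{w_t'(x)}{w_t(x)}.
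\]
At a fixed small $x\neq0$ this tends to $k_a(x)$, which has the sign of $k_a(0)$.
At $x=\Real x_t$ it equals $1/\Imag x_t+O(1)$, which has the opposite sign.
\end{proof}

\begin{theorem}
\label{thm:two handles}
For every $g\geq0$ and $a\in\calA^g$, the polynomial $(\lambda-1)^4a$ is a limit of elements of $\calT^{g+2}_1$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:closure} it suffices to approximate by elements of $\calS^{g+2}_1$.
The set of $a$ for which this is possible is closed.
After an arbitrarily small rotation we may therefore assume that $\hat b_a(1)\neq0$ and $k_a(0)\neq0$.

Let $U$ be any disc centered at $1$ whose closure contains no root of $a\hat b_a$.
By Lemma~\ref{lem:continuity} there is a smaller concentric disc $U'$ such that $\hat b_{a[\alpha_1][\alpha_2]}$ has no root on $\partial U$ for all distinct $\alpha_1,\alpha_2\in U'\cap\bbD$.
Suppose that none of these polynomials has a root on $U\cap\bbS^1$.
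The set of pairs $(\alpha_1,\alpha_2)$ is connected, so the number of roots in $U\cap\bbD$ is then the same for all of them.

Take $\alpha_1=e^{-t}$ with $t$ small and put $\tilde a=a[\alpha_1]$.
By Lemma~\ref{lem:one handle}, the polynomial $\hat b_{\tilde a}$ has no root on the boundary of $U\cap\bbD$, and there are points $e^{ix_\pm}\in U'\cap\bbS^1$ with $\pm k_{\tilde a}(x_\pm)>0$.
Let $m$ be the number of roots of $\hat b_{\tilde a}$ in $U\cap\bbD$.
Now apply Lemma~\ref{lem:one handle}(i) to $\tilde a$.
For small $s>0$, the choice $\alpha_2=e^{ix_+-s}$ gives $m$ roots in $U\cap\bbD$, whereas $\alpha_2=e^{ix_--s}$ gives $m+1$.
This is a contradiction.

So for some $\alpha_1,\alpha_2\in U'\cap\bbD$ the plane $\calB_{a[\alpha_1][\alpha_2]}$ has a common root in $U\cap\bbS^1$.
Rotating this root to $1$ gives an element of $\calS^{g+2}_1$.
As $U$ shrinks, these elements converge to $(\lambda-1)^4a$.
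\end{proof}

In particular the manifolds in Theorem~\ref{thm:closure} are not empty.

\section{Approximation of Surfaces by Tori}

To pass from curves to surfaces we use the representation of Dorfmeister, Pedit and Wu~\cite{DPW98}, which we now recall.
Put $\lambda=\zeta^2$ and
\[
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\qquad
S=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
A matrix function is \emph{twisted} if $X(-\zeta)=JX(\zeta)J$.
Let $\Lambda$ be the Banach Lie group of twisted loops $\bbS^1\to\mathrm{SL}(2,\bbC)$ of Sobolev class $W^{2,2}$, and let $\Lambda_+$ be the subgroup of loops that extend holomorphically to $\bbD$.
Each $\Phi\in\Lambda$ has a unique Iwasawa decomposition $\Phi=F\Phi_+$, with $F$ unitary, $\Phi_+\in\Lambda_+$, and $\Phi_+(0)$ positive diagonal.
The factors depend smoothly on $\Phi$.
Identify $\bbR^3$ with $\mathfrak{su}(2)$, with squared norm $\det$.
The Sym--Bobenko formula defines a smooth map
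\[
\Sym:\Lambda\to\bbR^3,
\qquad
\Sym\Phi=i\bigl(\partial_\zeta F\,F^{-1}+\tfrac12FJF^{-1}\bigr)\big|_{\zeta=1}.
\]
It is unchanged when $\Phi$ is multiplied on the right by an element of $\Lambda_+$, or on the left by a unitary loop $M$ with $M(1)=I$ and $\partial_\zeta M(1)=0$.

A \emph{potential} on a simply connected domain $D\subset\bbC$ is a holomorphic map $\xi$ from $D$ to the Lie algebra of $\Lambda$ of the form
\[
\xi=\zeta^{-1}\begin{pmatrix}0&s_1(z)\\s_2(z)&0\end{pmatrix}+(\text{nonnegative powers of }\zeta),
\qquad s_1\text{ nowhere zero}.
\]
In this section a prime denotes $\partial_z$.
If $\Phi:D\to\Lambda$ is a holomorphic solution of $\Phi'=\Phi\xi$, then $\Sym\Phi$ is a conformal immersion with $|H|=1$, whose Hopf differential is a fixed nonzero multiple of $s_1s_2\,\dd z^2$.
Conversely, up to an isometry of $\bbR^3$, every conformal CMC immersion of $D$ arises in this way, with $\Phi=I$ at a given base point.
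Note that if holomorphic maps $\Phi_n:D\to\Lambda$ converge locally uniformly to $\Phi$, then $\Sym\Phi_n\to\Sym\Phi$ in $C^\infty_{\mathrm{loc}}(D)$.

\subsection{Planes of Finite Type}

For a polynomial $\beta$ of degree at most $g$ write $\beta^*(\lambda)=\lambda^g\overline{\beta(\bar\lambda^{-1})}$.
Let $\calK^g$ be the set of matrices
\[
\eta=\begin{pmatrix}\gamma(\lambda)&\zeta^{-1}\beta(\lambda)\\\zeta^{-1}\beta^*(\lambda)&-\gamma(\lambda)\end{pmatrix},
\qquad\gamma\in\PR^{g-1},\quad\deg\beta\leq g,
\]
for which $a_\eta=\lambda\gamma^2+\beta\beta^*$ satisfies $|a_\eta(0)|=1$.
Here $\PR^{-1}=\{0\}$.
We have $\eta^2=\lambda^{-1}a_\eta I$.
On the unit circle $\zeta^{1-g}\eta$ is Hermitian and $\lambda^{-g}a_\eta=|\gamma|^2+|\beta|^2$.
Each $\eta$ is a constant potential, and the immersions
\[
f_\eta:\bbC\to\bbR^3,
\qquad
f_\eta(z)=\Sym e^{z\eta},
\]
are the CMC planes of finite type with spectral genus at most $g$; see~\cite{BP95}.
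We first recall why the closing conditions produce tori.

\begin{lemma}
\label{lem:closing}
If $\eta\in\calK^g$ and $a_\eta\in\calT^g_1$, then $f_\eta$ is doubly periodic.
\end{lemma}
\begin{proof}
Write $a=a_\eta$.
Let $b\in\calB_a$ have its periods and Sym integrals in $4\pi i\bbZ$.
Let $q$ be the odd primitive of $\Theta_b$ near $P_0$, continued analytically.
Then $e^q$ is single-valued and is inverted by $\sigma$.
It is unimodular over $\bbS^1$, because $\Real q=h_b$.
It equals $1$ at $y_\pm$, because $2q(y_+)$ is a Sym integral.
With $\theta=\nu/\lambda$, so that $\eta^2=\theta^2I$, put
\[
M=\cosh q\cdot I+\frac{\sinh q}{\theta}\,\eta .
\]
Both coefficients are holomorphic functions of $\lambda\in\bbC^\times$, and $M\in\Lambda$.
On $\bbS^1$ the matrix $M$ is normal with eigenvalues $e^{\pm q}$, hence unitary.
We have $M(1)=I$, and $\partial_\zeta M(1)=0$ since $b(1)=0$.

Near $\lambda=0$ we have $M=\exp(q\eta/\theta)$, where $q/\theta$ is holomorphic in $\lambda$ with value $w=-2b(0)/a(0)$ at $0$.
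Hence $M^{-1}e^{w\eta}\in\Lambda_+$.
From $e^{(z+w)\eta}=Me^{z\eta}(M^{-1}e^{w\eta})$ we obtain $f_\eta(z+w)=f_\eta(z)$.
By hypothesis $\calB_a$ has a basis of such $b$, and by (F2) the two periods $w$ are independent over $\bbR$.
\end{proof}

Next we lift convergence of curves to convergence of potentials.
Call $\eta\in\calK^g$ \emph{generic} if $\beta$ has no root on $\bbS^1$ and $a_\eta$ has simple roots, so that $a_\eta\in\calA^g$.
Generic elements are dense.
Indeed, in the real vector space of all pairs $(\gamma,\beta)$ the first condition is open and dense.
The discriminant of $a_\eta$ is a polynomial on this space, and it is nonzero when $\gamma=0$ and $\beta$ has $g$ distinct roots in $\bbD\setminus\{0\}$.
The condition $|a_\eta(0)|=1$ can be restored by scaling.

\begin{lemma}
\label{lem:lifting}
Let $\eta\in\calK^g$ be generic, let $k\in\{0,2\}$, and let $a_n\in\calA^{g+k}$ converge to $(\lambda-1)^{2k}a_\eta$.
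After passing to a subsequence, there are $\eta_n\in\calK^{g+k}$ with $a_{\eta_n}=a_n$ and $\eta_n\to(\lambda-1)^k\eta$.
\end{lemma}
\begin{proof}
Let $t_je^{i\phi_j}$, for $1\leq j\leq k$, be the roots of $a_n$ in $\bbD$ that tend to $1$, with $t_j\to1$ and $\phi_j\to0$.
The polynomials $r_n=\prod_je^{-i\phi_j/2}(\lambda-e^{i\phi_j})\in\PR^k$ converge to $(\lambda-1)^k$.
Put $\gamma_n=r_n\gamma$ and $d_n=a_n-\lambda\gamma_n^2$.
On $\bbS^1$ we have
\[
\lambda^{-g-k}a_n=v_n\prod_j|\lambda-t_je^{i\phi_j}|^2,
\qquad
|\lambda-t_je^{i\phi_j}|^2\geq t_j|\lambda-e^{i\phi_j}|^2,
\]
where $v_n\to|\gamma|^2+|\beta|^2$ uniformly.
As $\beta$ has no root on $\bbS^1$, it follows for large $n$ that
\[
\lambda^{-g-k}d_n\geq\Bigl(v_n-\frac{|\gamma|^2}{\prod_jt_j}\Bigr)\prod_j|\lambda-t_je^{i\phi_j}|^2>0
\qquad\text{on }\bbS^1.
\]
So the roots of $d_n$ form $g+k$ pairs $\{\alpha,\bar\alpha^{-1}\}$.
Moreover $d_n\to\tilde\beta\tilde\beta^*$, where $\tilde\beta=(\lambda-1)^k\beta$ has degree exactly $g+k$ and $\tilde\beta(0)\neq0$.
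Along a subsequence we can therefore select one root from each pair so that the selected roots converge to those of $\tilde\beta$.
Let $\beta_n$ be a polynomial with the selected roots.
By positivity we can choose the modulus of its leading coefficient so that $\beta_n\beta_n^*=d_n$, and then its argument so that $\beta_n\to\tilde\beta$.
The pair $(\gamma_n,\beta_n)$ defines $\eta_n$.
\end{proof}

\begin{theorem}
\label{thm:finite type}
For every $\eta\in\calK^g$, the immersion $f_\eta$ is a limit in $C^\infty_{\mathrm{loc}}(\bbC)$ of doubly periodic conformal CMC immersions with nonsingular spectral curves of genus $g+2$.
\end{theorem}
\begin{proof}
We may assume that $\eta$ is generic.
Theorem~\ref{thm:two handles} and Lemma~\ref{lem:lifting} give $\eta_n\to(\lambda-1)^2\eta$ with $a_{\eta_n}\in\calT^{g+2}_1$.
By Lemma~\ref{lem:closing} the immersions $f_{\eta_n}$ are doubly periodic.
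Their limit is $f_\eta$, because
\[
e^{z(\lambda-1)^2\eta}=e^{z\eta}\,e^{z(\lambda^2-2\lambda)\eta}
\]
and the last factor lies in $\Lambda_+$.
\end{proof}

\subsection{Arbitrary Potentials}

A surface of finite type has a Killing field that is polynomial in $\zeta^{\pm1}$.
For a general potential there is only a formal series, which need not converge.
We truncate this series and use it on a small circle $|\zeta|\approx r$.
There the solution $\Phi$ may be as large as $e^{|z|/r}$.
For an entire potential, however, the truncation error can be made smaller than $e^{-c/r}$ with $c$ as large as we please.

Below, $|\cdot|$ is the operator norm, and $K$ denotes constants that do not depend on the truncation order $m$.

\begin{lemma}
\label{lem:killing}
Let $\xi=\zeta^{-1}S+V$ be a potential with $V$ polynomial in $(z,\zeta)$, and let $R>0$.
For each large integer $m$ put $r=50R/(em)$.
Then there is a traceless twisted $Y$, with $Y-\zeta^{-1}S$ polynomial in $(z,\zeta)$, such that
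\[
|Y-\xi|\leq K,
\qquad
|Y'+[\xi,Y]|\leq Kme^{-m}
\qquad\text{for }|z|\leq R,\ 0<|\zeta|\leq r.
\]
\end{lemma}
\begin{proof}
For traceless $X$, the matrix $X^\parallel=\frac12(X+SXS)$ is a multiple of $S$, and $X^\perp=X-X^\parallel$ anticommutes with $S$.
Note that $[X,S]^\parallel=0$.
Put $\calD Z=Z'+[V,Z]$ and define polynomials in $(z,\zeta)$ by
\[
Z_0=S,
\qquad
X_{n+1}=-\tfrac12S\,\calD Z_n,
\qquad
Z_{n+1}=X_{n+1}-\int_0^z[V,X_{n+1}]^\parallel\,\dd z .
\]
We have $(\calD Z_0)^\parallel=0$.
If $(\calD Z_n)^\parallel=0$, then $X_{n+1}$ anticommutes with $S$, and
\[
[S,Z_{n+1}]=-\calD Z_n,
\qquad
\calD Z_{n+1}=X_{n+1}'+[V,Z_{n+1}]^\perp .
\]
In particular $(\calD Z_{n+1})^\parallel=0$, so these identities hold for all $n$.
Since $JSJ=-S$, induction also shows that $\zeta^{n-1}Z_n$ is twisted.
For $Y=\sum_{n=0}^m\zeta^{n-1}Z_n$ the terms of $Y'+[\xi,Y]$ cancel in pairs, leaving
\begin{equation}
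\label{eq:error}
Y'+[\xi,Y]=\zeta^{m-1}\calD Z_m=-2\zeta^{m-1}SX_{m+1}.
\end{equation}

Let $\|\cdot\|_s$ be the supremum over $|z|\leq s$ and $|\zeta|\leq1$, and put $\delta=50R/m=er$.
For $n\geq1$ and $\delta<s\leq51R$ we have $\|Z_n\|_s\leq K\|X_n\|_s$.
Cauchy's estimate then gives
\[
\|X_{n+1}\|_{s-\delta}\leq\Bigl(\frac1{2\delta}+K\Bigr)\|X_n\|_s\leq\frac1\delta\|X_n\|_s
\]
once $m$ is large.
Starting from $s=51R$, we may iterate this $m$ times.
Hence $\|X_n\|_R$ and $\|Z_n\|_R$ are at most $K\delta^{1-n}$ for $1\leq n\leq m+1$.
For $|\zeta|\leq r$ and $1\leq n\leq m$ this gives $|\zeta^{n-1}Z_n|\leq Ke^{1-n}$, and summing proves the first bound.
The right-hand side of~\eqref{eq:error} is at most $Kr^{m-1}\delta^{-m}=Kr^{-1}e^{-m}$, which proves the second.
\end{proof}

\begin{lemma}
\label{lem:polynomial}
Let $\xi$ be as in Lemma~\ref{lem:killing}, and let $\Phi'=\Phi\xi$, where $\Phi(0)=C\in\mathrm{SL}(2,\bbC)$ is diagonal and independent of $\zeta$.
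Then $\Sym\Phi$ is a limit in $C^\infty_{\mathrm{loc}}(\bbC)$ of immersions $f_\eta$ with $\eta\in\bigcup_g\calK^g$.
\end{lemma}
\begin{proof}
Fix $R$ and take $m$, $r$ and $Y$ from Lemma~\ref{lem:killing}.
Put $\eta_0=CY(0,\zeta)C^{-1}$ and
\[
\eta=\eta_0+\zeta^{2g-2}\,\overline{\eta_0(\bar\zeta^{-1})}^{\,T}.
\]
If $g$ is large enough, depending on $m$, then $\eta\in\calK^g$ with $a_\eta(0)=1$, and $|\eta-\eta_0|\leq e^{-m}$ for $|\zeta|\leq r$.

We compare $e^{z\eta}$ with $\Phi$ for $|z|\leq R$ and $r/2\leq|\zeta|\leq r$.
Gronwall's inequality gives $|\Phi^{\pm1}|\leq Ke^{2R/r}\leq Ke^{m/9}$, because $e/25<1/9$.
Integrating $(\Phi Y\Phi^{-1})'=\Phi(Y'+[\xi,Y])\Phi^{-1}$ shows that $|\Phi Y\Phi^{-1}-\eta|\leq Kme^{-7m/9}$.
Therefore
\begin{equation}
\label{eq:comparison}
|\Phi^{-1}\eta\Phi-Y|\leq Kme^{-5m/9}\leq Ke^{-m/2}.
\end{equation}
The matrix $G=\Phi^{-1}e^{z\eta}C$ solves $G'=(\Phi^{-1}\eta\Phi-\xi)G$ with $G(0)=I$.
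Let $G_+$ solve $G_+'=(Y-\xi)G_+$ with $G_+(0)=I$.
It is twisted, has determinant $1$, and is entire in $\zeta$.
Since $|Y-\xi|\leq K$, estimate~\eqref{eq:comparison} and Gronwall's inequality show that $E=GG_+^{-1}$ satisfies
\[
|E-I|\leq Ke^{-m/2}
\qquad\text{for }|z|\leq R,\ r/2\leq|\zeta|\leq r.
\]

It remains to transfer this to the unit circle.
We work in the Banach algebra of Laurent series with the norm $\sum_j|E_j|(3r/4)^j$.
By Cauchy's estimates, $E-I$ has norm at most $Ke^{-m/2}$ there.
Let $\pi_-$ be the projection onto the negative powers of $\zeta$.
The equation
\[
L=I-\pi_-\bigl(L(E-I)\bigr)
\]
is solved by a Neumann series.
The solution is twisted and holomorphic in $z$.
It is also holomorphic for $|\zeta|>3r/4$, where $|L-I|\leq Ke^{-m/2}$, and $L(\infty)=I$.
By construction $\pi_-(LE)=0$.
Since $E$ is holomorphic on $\bbC^\times$, the product $LE$ extends to an entire function of $\zeta$.
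By Liouville's theorem $\det L=\det(LE)=1$.
Now
\[
e^{z\eta}=\Phi L^{-1}\cdot(LE)\,G_+C^{-1},
\qquad
(LE)\,G_+C^{-1}\in\Lambda_+,
\]
so that $f_\eta=\Sym(\Phi L^{-1})$ for $|z|<R$.
As $m\to\infty$ we have $L\to I$ in $\Lambda$, uniformly in $z$.
Hence $f_\eta\to\Sym\Phi$ smoothly on compact subsets of $\{|z|<R\}$, and $R$ was arbitrary.
\end{proof}

\begin{theorem}
\label{thm:approximation}
Let $D\subset\bbC$ be a simply connected domain, and let $f:D\to\bbR^3$ be a conformal CMC immersion whose Hopf differential is a nonzero constant multiple of $\dd z^2$.
Then there are doubly periodic conformal CMC immersions $f_n:\bbC\to\bbR^3$ that converge to $f$ in $C^\infty_{\mathrm{loc}}(D)$.
\end{theorem}
\begin{proof}
After an affine change of $z$ and an isometry of $\bbR^3$, we have $0\in D$ and $f=\Sym\Phi$, where $\Phi(0)=I$ and the potential satisfies $s_1s_2=1$.
Choose a holomorphic square root $s$ of $s_1$ and replace $\Phi$ by $\Phi\diag(s,s^{-1})$.
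This does not change $f$.
The initial value becomes a constant diagonal matrix $C$, and the potential becomes $\zeta^{-1}S+V$, where $V$ contains only nonnegative powers of $\zeta$.

Truncate the $\zeta$-series of $V$, and approximate the finitely many remaining coefficients by polynomials in $z$, using Runge's theorem.
This approximates $V$ locally uniformly on $D$ by traceless twisted polynomials in $(z,\zeta)$.
The corresponding solutions with initial value $C$ converge locally uniformly to $\Phi$.
So $f$ is a limit of immersions as in Lemma~\ref{lem:polynomial}.
These are limits of immersions $f_\eta$, which in turn are limits of doubly periodic immersions by Theorem~\ref{thm:finite type}.
A diagonal sequence completes the proof.
\end{proof}

\section{The Simply Connected Limits of Tori}

We finally show that there are no other nonspherical simply connected limits.
The reason is that convergence fills in the holes of a domain, as it does for polynomials.
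The \emph{hull} of a domain $D_0\subset\bbC$ is the union of $D_0$ with the interiors of all smooth Jordan curves in $D_0$.
It is a simply connected domain.

\begin{lemma}
\label{lem:hull}
Let $f_n:\bbC\to\bbR^3$ be in normal form and converge in $C^\infty_{\mathrm{loc}}(D_0)$ to an immersion $f$.
Then $f$ extends to an immersion in normal form of the hull $D$ of $D_0$.
\end{lemma}
\begin{proof}
The principal curvatures of $f_n$ are $1\pm e^{-2u_n}$.
So its Gauss map $N_n$, which is harmonic, has $|\nabla N_n|^2=4\cosh2u_n$.
With $X=(x,y)$, every solution of~\eqref{eq:sinh} satisfies the Pohozaev identity
\[
\operatorname{div}\Bigl((X\cdot\nabla u)\nabla u-\tfrac12|\nabla u|^2X+\cosh(2u)\,X\Bigr)=2\cosh2u.
\]
Hence the energy of $N_n$ inside a Jordan curve in $D_0$ is a boundary integral, and is bounded in $n$.
The energies are thus locally bounded on $D$.
By the compactness and removable singularity theorems of Sacks and Uhlenbeck~\cite{SU81}, a subsequence converges smoothly, away from a discrete subset of $D$, to a map $N$ that is smooth and harmonic on all of $D$.

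Any immersion in normal form and its Gauss map satisfy
\[
2f_x=-N_x+N\times N_y,
\qquad
2f_y=-N_y-N\times N_x,
\qquad
|N_x|^2-|N_y|^2=4.
\]
For the limit $N$, the last identity holds on $D$ by continuity.
For the same reason the first two formulas define a smooth closed one-form on $D$, which extends $\dd f$.
A primitive of it extends $f$.
The extension is weakly conformal, and $2|f_x|\geq|N_x|-|N_y|>0$, so it is an immersion.
It is in normal form away from a discrete set, hence everywhere.
\end{proof}

\begin{theorem}
\label{thm:limits}
Let $M$ be a connected and simply connected surface, and let $f:M\to\bbR^3$ be a CMC immersion whose image does not lie in a round sphere.
The following are equivalent.
\begin{enumerate}
\item[(i)] $f$ is a limit of tori.
\item[(ii)] $f=\hat f\circ z$, where $z:M\to D$ is a local diffeomorphism into a simply connected domain $D\subset\bbC$, and $\hat f:D\to\bbR^3$ is in normal form.
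\end{enumerate}
In particular, every nonumbilic point of any CMC surface has a neighborhood that is a limit of tori.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:approximation} shows that (ii) implies (i).
Assume (i).
By Hopf's theorem $M$ is not a sphere, so we may take the $M_n$ to be discs.
Lift $\phi_n$ to a map $z_n:M_n\to\bbC$ that vanishes at a fixed base point, where $f_n$ is now regarded as an immersion of $\bbC$ in normal form.
On any compact set, $z_n$ is an orientation preserving local diffeomorphism for large $n$.
The Hopf differential of $f_n\circ z_n$ is $\dd z_n^2$, and so $\dd z_n^2$ converges smoothly to the Hopf differential $\calQ\not\equiv0$ of $f$.

In a holomorphic coordinate $s+it$ on $M$, the nowhere vanishing functions $(\partial_sz_n)^2$ converge locally uniformly to the holomorphic coefficient of $\calQ$.
Their winding numbers along small circles are zero, so $\calQ$ has no zeros.
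Thus $\calQ=\dd z^2$ for a local biholomorphism $z:M\to\bbC$ that vanishes at the base point.
After changing signs, $z_n\to z$ in $C^\infty_{\mathrm{loc}}(M)$.

Near each point of $M$, local inverses of $z_n$ converge smoothly to a local inverse of $z$.
It follows that $f_n$ converges in $C^\infty_{\mathrm{loc}}(z(M))$ to an immersion $\hat f$ with $f=\hat f\circ z$.
By Lemma~\ref{lem:hull}, $\hat f$ extends to the hull of $z(M)$.
\end{proof}

\begin{corollary}
\label{cor:sinh}
A real solution of~\eqref{eq:sinh} on a domain $D_0\subset\bbC$ is a limit in $C^\infty_{\mathrm{loc}}(D_0)$ of real doubly periodic solutions if and only if it extends to a solution on the hull of $D_0$.
In that case the approximating solutions can be chosen to come from CMC tori in $\bbR^3$.
\end{corollary}
\begin{proof}
If the solution extends, apply Theorem~\ref{thm:approximation} to the corresponding immersion of the hull.
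The approximating immersions have Hopf differentials $c_n\,\dd z^2$ with $c_n\to1$, and rescaling $z$ by factors tending to $1$ puts them in normal form.
Conversely, suppose that entire solutions converge on $D_0$.
Normalize the positions and frames of the corresponding immersions at one point of $D_0$.
Integrating the frame equations along paths shows that the immersions converge on $D_0$, and Lemma~\ref{lem:hull} applies.
\end{proof}

Combined with the density theorem of~\cite{CS16a}, the approximation argument also applies in the three-sphere, and in particular to minimal tori there.

\begin{corollary}
Let $H\in\bbR$ and let $D\subset\bbC$ be a simply connected domain.
Every conformal immersion $D\to\bbS^3$ with mean curvature $H$ and constant nonzero Hopf differential is a limit in $C^\infty_{\mathrm{loc}}(D)$ of doubly periodic conformal immersions $\bbC\to\bbS^3$ with mean curvature $H$.
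\end{corollary}
\begin{proof}
These immersions arise from the same potentials, with $\Sym\Phi$ replaced by $F(\zeta_1)\,T\,F(\zeta_2)^{-1}$; see~\cite{Bob91}.
Here $T$ is a constant diagonal unitary matrix and $\zeta_1,\zeta_2\in\bbS^1$ have distinct squares.
All three depend only on $H$.
This map is again smooth and invariant under $\Lambda_+$.
So Lemma~\ref{lem:polynomial} and the proof of Theorem~\ref{thm:approximation} reduce the claim to $\Phi=e^{z\eta}$ with generic $\eta\in\calK^g$.

The main theorem of~\cite{CS16a} says that, for a dense set of $a\in\calA^g$, the plane $\calB_a$ has a basis whose periods and whose Sym integrals over $\zeta_1^2$ and $\zeta_2^2$ lie in $2\pi i\bbZ$.
By Lemma~\ref{lem:lifting} with $k=0$, we may assume that $a_\eta$ is such a polynomial.
The proof of Lemma~\ref{lem:closing} then gives two independent periods with $M(\zeta_1)=M(\zeta_2)=I$.
\end{proof}

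\begin{example}
Carberry, Klein and Schmidt~\cite{CKS21} study minimal surfaces that arise by blowing up CMC tori of bounded spectral genus.
Without that bound, \emph{every} conformal minimal immersion $f:D\to\bbR^3$ of a simply connected domain with $\fII=\dd x^2-\dd y^2$ is a limit of enlarged CMC tori.
This includes Enneper's surface and the helicoid.

To see this, write $\fI=e^{2v}|\dd z|^2$, so that $v$ solves
\[
\Delta v+H^2e^{2v}-e^{-2v}=0
\]
with $H=0$.
By strict domain monotonicity of eigenvalues, $D$ is exhausted by smooth, relatively compact, simply connected domains on which $\Delta+2e^{-2v}$ has no Dirichlet kernel.
On each of them the implicit function theorem gives solutions $v_H\to v$ as $H\downarrow0$.
The immersions with $\fI=e^{2v_H}|\dd z|^2$ and $\fII=H\fI+\dd x^2-\dd y^2$, suitably positioned, converge to $f$.
By Theorem~\ref{thm:approximation} and scaling, each of them is a limit of tori of mean curvature $H$.
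\end{example}

\begin{thebibliography}{CKKS21}

\bibitem[Bob91]{Bob91}
A.~I. Bobenko, All constant mean curvature tori in $\bbR^3$, $S^3$, $H^3$ in terms of theta-functions, \emph{Math. Ann.} 290 (1991), 209--245.

\bibitem[BP95]{BP95}
F.~E. Burstall and F.~Pedit, Dressing orbits of harmonic maps, \emph{Duke Math. J.} 80 (1995), 353--382.

\bibitem[CKKS21]{CKKS21}
E.~Carberry, M.~Kilian, S.~Klein and M.~U. Schmidt, The space of genus two spectral curves of constant mean curvature tori in $\bbR^3$, arXiv:2110.00436.

\bibitem[CKS21]{CKS21}
E.~Carberry, S.~Klein and M.~U. Schmidt, Blowing up sequences of constant mean curvature tori in $\bbR^3$ to minimal surfaces, arXiv:2110.01574.

\bibitem[CS16a]{CS16a}
E.~Carberry and M.~U. Schmidt, The closure of spectral data for constant mean curvature tori in $S^3$, \emph{J. Reine Angew. Math.} 721 (2016), 149--166.

\bibitem[CS16b]{CS16b}
E.~Carberry and M.~U. Schmidt, The prevalence of tori amongst constant mean curvature planes in $\bbR^3$, \emph{J. Geom. Phys.} 106 (2016), 352--366.

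\bibitem[DPW98]{DPW98}
J.~Dorfmeister, F.~Pedit and H.~Wu, Weierstrass type representation of harmonic maps into symmetric spaces, \emph{Comm. Anal. Geom.} 6 (1998), 633--668.

\bibitem[EKT93]{EKT93}
N.~M. Ercolani, H.~Kn\"orrer and E.~Trubowitz, Hyperelliptic curves that generate constant mean curvature tori in $\bbR^3$, in \emph{Integrable Systems (Luminy, 1991)}, Birkh\"auser, 1993, 81--114.

\bibitem[GK11]{GK11}
S.~Grushevsky and I.~Krichever, Real-normalized differentials and the elliptic Calogero-Moser system, arXiv:1108.4211.

\bibitem[Hit90]{Hit90}
N.~J. Hitchin, Harmonic maps from a 2-torus to the 3-sphere, \emph{J. Differential Geom.} 31 (1990), 627--710.

\bibitem[HOS26]{HOS26}
N.~Hasse, R.~Ogilvie and M.~U. Schmidt, A new invariant for doubly periodic solutions of the sinh-Gordon equation, arXiv:2610.39935.

\bibitem[Jag94]{Jag94}
C.~Jaggy, On the classification of constant mean curvature tori in $\bbR^3$, \emph{Comment. Math. Helv.} 69 (1994), 640--658.

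\bibitem[KPS25]{KPS25}
M.~Knopf, R.~Pe\~na Hoepner and M.~U. Schmidt, Solutions of the sinh-Gordon equation of spectral genus two and constrained Willmore tori I, \emph{J. Geom. Anal.} 35 (2025), article 29.

\bibitem[\L oj65]{Loj65}
S.~\L ojasiewicz, \emph{Ensembles semi-analytiques}, IHES lecture notes, 1965.

\bibitem[Nei84]{Nei84}
A.~I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.

\bibitem[Ogi26]{Ogi26}
R.~Ogilvie, Whitham deformations of nodal spectral curves of the sinh-Gordon equation, arXiv:2610.40197.

\bibitem[PS89]{PS89}
U.~Pinkall and I.~Sterling, On the classification of constant mean curvature tori, \emph{Ann. of Math.} 130 (1989), 407--451.

\bibitem[SU81]{SU81}
J.~Sacks and K.~Uhlenbeck, The existence of minimal immersions of 2-spheres, \emph{Ann. of Math.} 113 (1981), 1--24.

\bibitem[Wen86]{Wen86}
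H.~C. Wente, Counterexample to a conjecture of H.~Hopf, \emph{Pacific J. Math.} 121 (1986), 193--243.

\end{thebibliography}
\end{document}
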